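\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Hg}{\mathrm{Hg}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
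\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Qtr}{\mathbb Q^{\mathrm{tr}}}
\newcommand{\Qcm}{\mathbb Q^{\mathrm{cm}}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}

\title{A converse to the Sato--Tate axioms for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Sato--Tate group of an abelian variety over a number field satisfies certain axioms, which in dimensions 2 and 3 are known not to be sufficient. We show that the Hodge axiom alone is sufficient, in every dimension, once a field of coefficients is allowed. A closed subgroup of $\USp(2g)$, with any group of components, is the Sato--Tate group of an abelian variety with real multiplication of relative dimension $g$ if and only if its identity component is generated by Hodge circles. This yields an unconditional classification of the algebraic monodromy groups of subrepresentations of Tate modules. For rational coefficients we give an exact criterion for the identity component. We then show that its natural group-theoretic form holds in all dimensions if and only if every finite group is a Galois group over $\Q$.
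\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sato--Tate groups and their axioms}

Let $A$ be a $g$-dimensional abelian variety over a number field $k$. Its Sato--Tate group $\ST(A)$ is a closed subgroup of $\USp(2g)$, and the normalized Euler factors of $A$ are expected to be distributed like the characteristic polynomials of random elements of $\ST(A)$ \cite[Chapter~8]{Ser12}. To know which distributions can appear, one has to know which groups occur.

The main constraint comes from Hodge theory. Let $G$ be a closed subgroup of $\U(n)$. A \emph{Hodge circle} of $G$ is a homomorphism $\theta\colon\U(1)\to G$ such that every eigenvalue of $\theta(u)$ is $u$ or $u^{-1}$. We say that $G$ satisfies the \emph{Hodge condition} if it has a Hodge circle and its Hodge circles generate the identity component $G^0$. For $G\subseteq\USp(2g)$ this is axiom (ST2) of \cite{FKS21}.

\subsection{Earlier classifications}

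Fit\'e, Kedlaya, Rotger, and Sutherland \cite{FKRS12} treated abelian surfaces, and Fit\'e, Kedlaya, and Sutherland \cite{FKS21} treated abelian threefolds. They enumerate candidate groups using the axioms, discard some (3 and 23, respectively) by the theory of complex multiplication, and give examples for the others. The introduction of \cite{FKS21} lists the obstacles in higher dimension. Among them are the determination of identity components, the combinatorics of CM types, Schur indices, and the sheer number of cases.

For connected groups there is a theory in every dimension, phrased in terms of algebraic groups over $\Q$. The symplectic embeddings of Shimura data were determined by Satake \cite{Sat65} and Deligne \cite[\S2.3]{Del79}. Mumford--Tate groups over $\Q$ are described in \cite{Pat16,Mil20}, and the Galois groups of CM fields are studied in \cite{Dod84}. On the $\ell$-adic side, Pink \cite{Pin98} proved the analogue of the Hodge condition. These works do not address the existence of a prescribed disconnected group.

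\subsection{Abelian varieties with coefficients}

An \emph{abelian variety with coefficients} is an abelian variety $A$ over a number field $k$, together with a number field $E\subset\C$ and a unital embedding $E\to\End(A)_\Q$. Its \emph{rank} is $n=2\dim A/[E:\Q]$. Its Sato--Tate group $\ST(A,E)\subseteq\U(n)$ is the image of $\ST(A)$ acting on $H_1(A,\Q)\otimes_E\C$. This is the group attached to the degree-$n$ $L$-function of $A$ with coefficients in $E$.

If $E$ is totally real and is fixed by the Rosati involution of some polarization, we speak of \emph{real multiplication}. Then $n=2g$ and $\ST(A,E)\subseteq\USp(2g)$. The case $E=\Q$ is the one considered in \cite{FKRS12,FKS21}. Our main result is the following.

\begin{theorem}\label{T:main}
Let $G$ be a closed subgroup of $\U(n)$, where $n\geq1$.
\begin{enumerate}[{\rm(a)}]
\item The group $G$ is the Sato--Tate group of an abelian variety with coefficients of rank $n$ if and only if it satisfies the Hodge condition.
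\item If $n=2g$ and $G\subseteq\USp(2g)$, then $G$ is the Sato--Tate group of an abelian variety with real multiplication of rank $2g$ if and only if it satisfies the Hodge condition.
\end{enumerate}
In both cases the abelian variety can be chosen to satisfy the Mumford--Tate conjecture.
\end{theorem}

The theorem has a purely $\ell$-adic form, in which no case of the Mumford--Tate conjecture is assumed.

\begin{corollary}\label{C:ladic}
Let $\ell$ be a prime, $n\geq1$, and $\bL$ an algebraic subgroup of $\GL_n$ over $\Qbar_\ell$. The following are equivalent.
\begin{enumerate}[{\rm(i)}]
\item There is an abelian variety $A$ over a number field $k$ such that $\bL$ is the Zariski closure of the image of $G_k$ on an $n$-dimensional subrepresentation of $V_\ell(A)\otimes\Qbar_\ell$.
\item The group $\bL$ is reductive and contains the scalars, and $\bL^0$ is generated by cocharacters with weights in $\{0,1\}$.
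\end{enumerate}
\end{corollary}

\subsection{Rational coefficients}

Now let $G\subseteq\USp(2g)$ be closed and connected, and put $V=\C^{2g}$. Let $\Out(G,V)$ be the group of outer automorphisms of $G$ that preserve the isomorphism class of $V$. This finite group acts on the conjugacy classes of Hodge circles. It contains the central element $\iota$ that takes every representation to its dual.

\begin{theorem}\label{T:connected}
A connected closed subgroup $G\subseteq\USp(2g)$ is the Sato--Tate group of a $g$-dimensional abelian variety over a number field if and only if there are a Hodge circle $\theta$ and a continuous homomorphism $\rho\colon G_\Q\to\Out(G,V)$ such that
\begin{enumerate}[{\rm(i)}]
\item $\rho$ takes complex conjugation to $\iota$;
\item the conjugacy classes in the $\rho(G_\Q)$-orbit of $\theta$ generate $G$.
\end{enumerate}
\end{theorem}

We say that $G$ satisfies the \emph{strong Hodge condition} if it is generated by the conjugacy classes in the $\Out(G,V)$-orbit of a single Hodge circle. This condition involves only $G$ and $V$, and by Theorem~\ref{T:connected} it is necessary.

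\begin{theorem}\label{T:IGP}
The following statements hold.
\begin{enumerate}[{\rm(a)}]
\item For each finite group $\Gamma$ of order $n\geq7$ there is an explicit torus $T_\Gamma\subseteq\USp(2g)$, with $g\leq n^5$, that satisfies the strong Hodge condition. It is the Sato--Tate group of a $g$-dimensional abelian variety if and only if $\Gamma$ is the Galois group of a totally real extension of $\Q$.
\item The strong Hodge condition characterizes the connected Sato--Tate groups of abelian varieties in all dimensions if and only if every finite group is a Galois group over $\Q$.
\item Unconditionally, the strong Hodge condition is sufficient whenever $\Out(G,V)$ is solvable, and in particular for $g\leq4$.
\end{enumerate}
\end{theorem}

\subsection{New phenomena}

\begin{itemize}
\item All the groups discarded in \cite{FKRS12,FKS21} on account of CM types occur with real multiplication. So does the full normalizer of $\U(1)^g$ in $\USp(2g)$, for every $g$. Every obstruction other than the Hodge condition is thus a restriction on the field of coefficients.
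\item If $G^0$ is a torus, the variety we construct has complex multiplication over $\Qbar$, so its Frobenius classes are known to be equidistributed \cite[Proposition~16]{Joh17}. Each such $G$ therefore gives the actual limiting distribution of the Euler factors of an $L$-function.
\item The group $\U(2)\subset\USp(4)$ satisfies the Hodge condition. It fails the strong one, because each of its Hodge circles lies in the center or in $\mathrm{SU}(2)$. It occurs with real multiplication but not with rational coefficients.
\item A list of the Sato--Tate groups with rational coefficients in every dimension would settle the inverse Galois problem. The tori on the list would already do so.
\end{itemize}

\subsection{Ingredients of the classification}

The upper bounds follow quickly from the definition of the Mumford--Tate group (\S\ref{S:upper}). The lower bound in Theorem~\ref{T:main} is proved without any enumeration, in three steps.

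\begin{itemize}
\item We pass from $G$ to a subgroup $N$ with the same component group, whose identity component is a maximal torus $T$. We distribute the Hodge circles of $T$ over the embeddings of a CM field in such a way that Galois conjugation reproduces the action of $N/T$ (\S\ref{SS:model}, \S\ref{SS:CM}).
\item We descend the resulting CM abelian variety to a field over which every component of $N$ appears (\S\ref{SS:descent}). The obstruction is an extension of a finite Galois group by a torus. Positivity of the polarization shows that this extension has a finite supplement over a totally real field of coefficients, and the rest of the obstruction is removed by extending the base field. The method is related to Ribet's descent of $\Q$-curves \cite{Rib92} and to the Taniyama group \cite{Del82b}.
\item We deform the CM variety inside a special subvariety, which enlarges $T$ to $G^0$ and keeps the components (\S\ref{SS:deform}). The final specialization is the argument of Serre \cite[\S10.6]{Ser89} and Noot \cite{Noo95}.
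\end{itemize}

\subsection{Desiderata}

We do not control the base field or the degree of the coefficient field. With rational coefficients we treat identity components only, so we do not obtain the list of all Sato--Tate groups of abelian fourfolds. We prove no equidistribution statement when $G^0$ is nonabelian.

\section{Conventions}

Number fields are subfields of $\Qbar\subset\C$. We write $G_k=\Gal(\Qbar/k)$ and let $c$ denote complex conjugation. Abelian varieties are taken up to isogeny, and $\End(A)$ consists of the endomorphisms defined over the base field.

Let $\Qtr$ be the field of all totally real algebraic numbers, and put $\Qcm=\Qtr(i)$. The field $\Qtr$ contains the square roots of its totally positive elements. The field $\Qcm$ contains every algebraic number all of whose conjugates have absolute value $1$. Every embedding of $\Qcm$ into $\C$ commutes with $c$.

``Generated'' refers to closed subgroups. For a compact group $G\subset\GL_n(\C)$ we write $G_\C$ for its Zariski closure. Sato--Tate groups are defined up to conjugacy. Closed subgroups of $\U(n)$, or of $\USp(2g)$, are conjugate there as soon as their Zariski closures are conjugate in the general linear group. Hermitian forms are linear in the first variable, and $x^*$ is the conjugate transpose of $x$.

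\section{Background on Sato--Tate groups}\label{S:background}

Let $A$ be an abelian variety over $k$ and $W=H_1(A(\C),\Q)$. Let $h\colon\U(1)\to\GL(W_\R)$ give the complex structure, and let $\psi$ be a polarization defined over $k$, with $\psi(v,h(i)v)>0$ for $v\neq0$. The Hodge group $\Hg(A)\subseteq\Sp(W,\psi)$ is the smallest $\Q$-subgroup through which $h$ factors. The Mumford--Tate group $\MT(A)=\Gm\cdot\Hg(A)$ is the stabilizer of the Hodge classes in $\bigoplus_m(W\otimes W^\vee)^{\otimes m}$.

We use the following consequences of Deligne's theorem that Hodge classes on abelian varieties are absolutely Hodge \cite[\S2]{Del82a}. The $\ell$-adic representation $\rho_\ell$ of $G_k$ preserves the $\Q$-space of Hodge classes and acts on it through a finite quotient, independently of $\ell$. The de Rham realizations of Hodge classes are defined over $\Qbar$, compatibly with this action.

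\begin{definition}
For $\sigma\in G_k$ put
\[
\bG_A(\sigma)=\{x\in\GL(W): xt=\sigma t\text{ for every Hodge class }t\}.
\]
This $\Q$-variety is the coset of $\MT(A)$ that contains $\rho_\ell(\sigma)$. The union of these cosets is a reductive group $\bG_A\subseteq\GSp(W,\psi)$. Let $\nu$ be its similitude character and $\bG_A^1$ the kernel of $\nu$. The \emph{Sato--Tate group} $\ST(A)$ is a maximal compact subgroup of $\bG^1_A(\C)$.
\end{definition}

This is the motivic definition of \cite{BK16}, and it agrees with that of \cite{FKS21} for $\dim A\leq3$. The Mumford--Tate conjecture for $A$ says that $\rho_\ell(G_k)$ is Zariski dense in $\bG_{A,\Q_\ell}$. It holds for every $\ell$ if it holds for one \cite[Theorem~4.3]{LP95}. It holds when $A$ is \emph{of CM type}, meaning that $\MT(A)$ is a torus \cite{Poh68}.

Endomorphisms of $W$ that commute with $\bG_A$ come from $\End(A)_\Q$. Hence every $\bG_A$-stable subspace of $W$ is $H_1(A',\Q)$ for an abelian subvariety $A'$ over $k$, and $\bG_{A'}(\sigma)$ is the image of $\bG_A(\sigma)$.

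The group $\bG_A^1(\C)$ is stable under adjoints for the positive Hermitian form $\psi(v,h(i)\bar w)$. Its unitary elements therefore form a maximal compact subgroup, and this subgroup meets every component. So for each $\sigma$ there is an $x\in\bG_A(\sigma)(\C)$ with
\begin{equation}\label{E:unitary}
\nu(x)=1,\qquad \bar x=h(i)^{-1}\,x\,h(i).
\end{equation}

\section{The classification upper bound}\label{S:upper}

\begin{proposition}\label{P:upper}
The conditions of Theorem~\ref{T:main} and Theorem~\ref{T:connected} are necessary.
\end{proposition}

\begin{proof}
Let $G=\ST(A)^0$ and $V=W_\C$, so that $G_\C=\Hg(A)_\C$. The $\Q$-structure of $\Hg(A)$ defines an action $\rho$ of $G_\Q$ on the based root datum of $G$. It takes values in $\Out(G,V)$, because $V$ is defined over $\Q$. By \eqref{E:unitary}, the group $\Hg(A)_\R$ is an inner form of the compact form. Hence $\rho(c)=\iota$.

The homomorphism $h$ is a Hodge circle, and $\sigma\in G_\Q$ acts on its conjugacy class through $\rho(\sigma)$. The classes in the orbit generate a normal subgroup of $\Hg(A)_\C$ that is defined over $\Q$ and contains the image of $h$. This subgroup is all of $\Hg(A)_\C$, which gives the conditions of Theorem~\ref{T:connected}. In particular $\ST(A)$ satisfies the Hodge condition. The same is then true of its image on any nonzero invariant subspace of $W_\C$.
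\end{proof}

\section{Methods for realizing groups}

\subsection{Finite supplements and lifting}

The first lemma is standard; compare \cite[Lemme~5.11]{BS64}.

\begin{lemma}\label{L:supplement}
Let $1\to D\to P\to\Pi\to1$ be an exact sequence of groups, with $\Pi$ of finite order $m$. Suppose that $D$ is abelian and divisible and that $D[m]$ is finite. Then some finite subgroup of $P$ surjects onto $\Pi$.
\end{lemma}

\begin{proof}
The class of the extension in $H^2(\Pi,D)$ is killed by $m$, so it comes from $H^2(\Pi,D[m])$.
\end{proof}

We use Hilbert's irreducibility theorem in the following form. If $Y\to X$ is a connected finite \'etale Galois cover of a normal variety of positive dimension over a number field, then some closed point of $X$ has connected fiber. To see this, apply the usual theorem to a generically finite rational map from $X$ to affine space.

\begin{lemma}\label{L:lift}
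Let $K/k_0$ be a Galois extension of number fields with group $\Pi$, and let $\Psi\to\Pi$ be a surjection of finite groups. Then there are a finite extension $k/k_0$ and a continuous surjection $\eta\colon G_k\to\Psi$ lifting $G_k\to\Pi$.
\end{lemma}

\begin{proof}
Let $Y$ be the open set of the regular representation of $\Psi$ over $\Q$ on which $\Psi$ acts freely. Let $\Psi$ act diagonally on $Y_K$, acting on $K$ through $\Pi$. Choose a closed point of the $k_0$-variety $Y_K/\Psi$ with connected fiber. The fiber is the spectrum of a finite extension $K'$ of $K$, on which $\Psi$ acts faithfully, extending its action on $K$. Take $k=(K')^\Psi$.
\end{proof}

\subsection{Deforming a variety of CM type}\label{SS:deform}

\begin{proposition}\label{P:deform}
Let $A_1$ be an abelian variety of CM type over $k$, with homology $W$ and a polarization $\psi$ defined over $k$. Let $\bH\subseteq\Sp(W,\psi)$ be a connected reductive $\Q$-subgroup such that
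\begin{enumerate}[{\rm(i)}]
\item $\bH$ contains $\Hg(A_1)$, and no proper normal $\Q$-subgroup of $\bH$ does;
\item $\bG_{A_1}$ normalizes $\bH$.
\end{enumerate}
Then there are an abelian variety $A$ over a finite extension of $k$ and an identification $H_1(A,\Q)=W$ under which $\bG_A=\bH\cdot\bG_{A_1}$. Moreover, $A$ satisfies the Mumford--Tate conjecture.
\end{proposition}

\begin{proof}
Put $\bG=\bH\cdot\bG_{A_1}$. If $\bH$ is a torus, then $\bH=\Hg(A_1)$ and we take $A=A_1$. Assume that $\bH$ is not a torus.

Let $M$ be the fine moduli space over $k$ of abelian varieties with a polarization of the same type as $\psi$ and an isomorphism of their $3$-torsion with $A_1[3]$. Then $A_1$ defines a point $x_1\in M(k)$. The component of $M(\C)$ through $x_1$ is the quotient of the Siegel space of $(W,\psi)$ by a torsion-free arithmetic group $\Lambda$.

Let $D$ be the $\bH(\R)^0$-orbit of the complex structure $h_1$ of $A_1$. Its image $S$ in $M_\C$ is a special subvariety; in particular it is closed, irreducible, and algebraic \cite{Del71}. The normalization $\tilde S$ is $\Lambda_D\backslash D$, where $\Lambda_D$ is the stabilizer of $D$ in $\Lambda$. The group $\Lambda_D$ contains $\Lambda\cap\bH(\R)^0$ with finite index. Let $\tilde x_1\in\tilde S$ be the image of $h_1$.

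We claim that $(\tilde S,\tilde x_1)$ is defined over $k$. Let $\mathcal T$ be the space of $\bH$-invariants in $\bigoplus_m(W\otimes W^\vee)^{\otimes m}$, whose pointwise stabilizer is $\Gm\cdot\bH$. By (i) it consists of Hodge classes of $A_1$, and by (ii) it is stable under $G_k$. The classes in $\mathcal T$ are Hodge classes for a complex structure $h$ exactly when $h$ factors through $\bH_\R$. For $h$ near $h_1$ this means that $h\in D$, since nearby homomorphisms $\U(1)\to\bH(\R)$ are conjugate.

Thus the branch of $S$ at $x_1$ given by $\tilde x_1$ is the reduced locus on which the horizontal continuations of the classes in $\mathcal T$ lie in $\mathrm{Fil}^0$. Its formal completion is determined by the Gauss--Manin connection, the Hodge filtration, and the span of the de Rham realization of $\mathcal T$. All three are defined over $k$. The branch is therefore stable under $\Aut(\C/k)$, and so is its Zariski closure $S$. This proves the claim.

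The universal abelian scheme now gives a representation on $W\otimes\Q_\ell$ of
\[
\pi_1(\tilde S,\tilde x_1)=\pi_1(\tilde S_{\Qbar},\tilde x_1)\rtimes G_k .
\]
Let $\pi'$ be the inverse image of $\bG(\Q_\ell)$. It contains $G_k$ and $\Lambda\cap\bH(\R)^0$. Hence it is open, and it is the fundamental group of a geometrically connected finite \'etale cover $S'\to\tilde S$.

Conjugation by $h_1(i)$ is a Cartan involution of $\bH_\R$, and $h_1$ has weights in $\{0,\pm2\}$ on the Lie algebra. So $h_1$ projects trivially to every compact factor of the adjoint group. By (i), no $\Q$-simple factor of $\bH^{\mathrm{der}}$ is compact. By Borel's density theorem, the Zariski closure of the image of $\pi'$ contains $\bH^{\mathrm{der}}$. It also contains $\bG_{A_1}$, since $A_1$ is of CM type. By (i) we have $\bH=\bH^{\mathrm{der}}\cdot\Hg(A_1)$, so this closure is $\bG_{\Q_\ell}$.

The image of $\pi'$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[\S10.6]{Ser89}. By Hilbert irreducibility there is a closed point of $S'$ whose Galois group has the same image as $\pi'$. Let $A$ be the fiber at this point, and identify $H_1(A,\Q)$ with $W$ along a path in $S'(\C)$. The complex structure of $A$ lies in $D$, so $\MT(A)\subseteq\bG^0$. The Galois image is Zariski dense in $\bG_{\Q_\ell}$, and together with $\MT(A)_{\Q_\ell}$ it generates $\bG_{A,\Q_\ell}$. Both assertions follow.
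\end{proof}

\section{The lower bound with coefficients}

Throughout this section $G\subseteq\U(n)$ satisfies the Hodge condition, and $\Gamma=G/G^0$. We fix a maximal torus $T$ of $G^0$ and a decomposition of $\C^n$ into irreducible representations of $G$.

\subsection{A model over a CM field}\label{SS:model}

\begin{lemma}\label{L:model}
There is a finite subgroup $\Phi\subseteq G$ normalizing $T$, with $\Phi G^0=G$ and $\Phi\cap G^0\subseteq T$. There is also a basis of $\C^n$, consisting of weight vectors and compatible with the fixed decomposition, in which
\begin{enumerate}[{\rm(i)}]
\item $G_\C$ is defined over $\Qcm$ and is stable under $x\mapsto x^*$;
\item the elements of $\Phi$ are unitary matrices with entries in $\Qcm$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer in $G$ of $T$ and a Weyl chamber is an extension of $\Gamma$ by $T$. By Lemma~\ref{L:supplement} it has the form $T\Phi$ with $\Phi$ finite. We may enlarge $\Phi$ so that distinct weights of $\C^n$ have distinct restrictions to $\Phi\cap T$.

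The finite group $\Phi$ permutes the simple root spaces. Choose a root vector in each orbit and translate it. This gives simple root vectors $e_\alpha$ that $\Phi$ permutes up to roots of unity. Let $f_\alpha$ be the opposite root vectors, with $[e_\alpha,f_\alpha]=\alpha^\vee$. If $\varphi\in\Phi$ takes $e_\alpha$ to $\zeta e_\beta$, then it takes $f_\alpha$ to $\bar\zeta f_\beta$. The $e_\alpha$, the $f_\alpha$, and the cocharacters of $T$ generate a split $\Q$-form $\mathfrak g$ of the Lie algebra of $G_\C$.

Let $U$ be one of the fixed summands, and let $U^+$ be the subspace killed by every $e_\alpha$. As a representation of the finite group $\Phi$, the space $U^+$ has a $\Qcm$-structure with an invariant totally positive Hermitian form. By our choice of $\Phi$, the weight spaces $U^+_\lambda$ are defined over $\Qcm$ and are mutually orthogonal. We have
\[
U=\bigoplus_\lambda L(\lambda)\otimes_\Q U_\lambda^+,
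\]
where $L(\lambda)$ is the irreducible $\mathfrak g$-module with a chosen vector of highest weight $\lambda$. Each $L(\lambda)$ has a positive definite rational form for which this vector has length $1$ and $e_\alpha$ is adjoint to $f_\alpha$. Thus $U$ acquires a $\Qcm$-structure and a totally positive Hermitian form.

The $\Qcm$-structure is generated from that of $U^+$ by the $f_\alpha$. The form is determined by its restriction to $U^+$ and by the relations $e_\alpha^*=f_\alpha$. Hence $\Phi$ preserves both. We finish by taking an orthonormal basis of weight vectors over $\Qcm$.
\end{proof}

We use this basis from now on, and put $N=T\Phi$. Then $N^0=T$ and $N/T=\Gamma$.

\subsection{A Hodge structure of CM type}\label{SS:CM}

Let $\Sigma$ be the set of Hodge circles of $T$. It is finite and nonempty, and it is stable under $\Gamma$ and under $\theta\mapsto-\theta$. The group $T$ contains the scalar $-1=\theta(-1)$.

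Embed $\Gamma$ in a symmetric group $\mathrm S_m$ with index at least $\#\Sigma$. Let $L_0$ be a totally real Galois extension of $\Q$ with group $\mathrm S_m$. Put $L=L_0(i)$, so that $\Gal(L/\Q)=\mathrm S_m\times\langle c\rangle$. By assigning values on coset representatives, we obtain a surjection
\[
\mu\colon\Gal(L/\Q)\to\Sigma,\qquad \mu(\gamma s)=\gamma\mu(s)\quad(\gamma\in\Gamma),\qquad\mu(cs)=-\mu(s).
\]
Let $k_0=L^\Gamma$, and write $\gamma(\sigma)\in\Gamma$ for the image of $\sigma\in G_{k_0}$.

Choose a totally real number field $F$ such that $E=F(i)$ contains $L$, the entries of the elements of $\Phi$, and a field of definition of $G_\C$. For an embedding $s\colon E\to\C$ put $\mu(s)=\mu(s|_L)$. We identify the real places of $F$ with the embeddings $s$ that fix $i$.

Let $W=E^n$, with weight decomposition $W=\bigoplus_\lambda W_\lambda$. Regard $W$ as a $\Q$-vector space, and give it the complex structure $h$ for which
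\[
h(u)\text{ acts on }W_\lambda\otimes_{E,s}\C\text{ by }u^{\langle\lambda,\mu(s)\rangle}.
\]
Then $W_\lambda$ is a sum of copies of the Hodge structure of CM type $\Theta_\lambda=\{s:\langle\lambda,\mu(s)\rangle=1\}$. The equivariance of $\mu$ gives
\begin{equation}\label{E:types}
\sigma\Theta_\lambda=\Theta_{\gamma(\sigma)\lambda}\qquad(\sigma\in G_{k_0}).
\end{equation}

We next choose a polarization adapted to $G$. For $\theta\in\Sigma$, let $\theta^\flat(z)$ act on $W_\lambda$ by $z^{(1-\langle\lambda,\theta\rangle)/2}$. This is a cocharacter of the diagonal torus $\Gm\cdot T_\C$, since $\theta^\flat(z)^2=z\,\theta(z)^{-1}$. Choose $a_\theta\in F^\times$ negative at exactly those real places $s$ for which $\mu(s)=\theta$, and put
\[
b=\prod_{\theta\in\Sigma}\theta^\flat(a_\theta),\qquad [v,w]=w^*bv,\qquad\psi(v,w)=\Tr_{E/\Q}\bigl(i\,[v,w]\bigr).
\]
At a real place $s$, write the real diagonal matrix $b$ as $\varepsilon|b|$, where $\varepsilon$ is its sign. Then $\varepsilon$ acts on $W_\lambda$ by $\langle\lambda,\mu(s)\rangle$, so
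\begin{equation}\label{E:sign}
h(i)=i\varepsilon\quad\text{on }W\otimes_{E,s}\C.
\end{equation}
It follows that $\psi$ is a polarization of $(W,h)$.

The matrix $b$ lies in $\Gm\cdot T_\C$. By Lemma~\ref{L:model}, the involution $x\mapsto b^{-1}(x^*)^{-1}b$ therefore preserves each component of $G_\C$ and of $N_\C$. So the groups $T_\C\subseteq N_\C\subseteq G_\C$ descend to $F$-subgroups
\[
\bT\subseteq\bN\subseteq\bU
\]
of the unitary group of $[\,,\,]$, and their components are defined over $F$. The torus $\bT$ is a power of the norm-one torus of $E/F$, and $h$ factors through $\Res_{F/\Q}\bT$.

Inside the group of unitary similitudes put $\bT^+=\Gm\cdot\bT$ and $\bN^+=\Gm\cdot\bN$. Let $\bN^+_\gamma$ be the component indexed by $\gamma\in\Gamma$. Since $-1\in\bT$, the similitude character $\nu$ has kernel $\bT$ on $\bT^+$ and kernel $\bN$ on $\bN^+$.

We are free to replace $F$ by a totally real finite extension and to extend scalars in all of these objects. This replaces the Hodge structure $W$ by a sum of copies of itself.

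\subsection{Descent}\label{SS:descent}

\begin{proposition}\label{P:descent}
After enlarging $F$, there are a finite extension $k/k_0$ with $\gamma(G_k)=\Gamma$ and an abelian variety $A_1$ over $k$ with Hodge structure $(W,h)$, such that $\psi$ is defined over $k$ and
\[
\bG_{A_1}(\sigma)\subseteq\Res_{F/\Q}\bN^+_{\gamma(\sigma)}\qquad(\sigma\in G_k).
\]
\end{proposition}

\begin{proof}
Let $A_0=\prod_\lambda A_\lambda$ be an abelian variety with Hodge structure $\bigoplus_\lambda W_\lambda$. It is of CM type, so it has a model over a finite extension of $k_0$. Let $B$ be the Weil restriction of this model to $k_0$. By \eqref{E:types}, for $\sigma\in G_{k_0}$ the conjugate $\sigma A_\lambda$ is $E$-linearly isogenous to $A_{\gamma(\sigma)\lambda}$. Hence $B_\Qbar$ is isogenous to a power of $A_0$, and $B$ and $A_0$ have the same Mumford--Tate group $\bM$. The inclusion of $\bM$ in $\Gm\cdot\Res_{F/\Q}\bT$ gives, by adjunction, a homomorphism
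\[
r\colon\bM_F\to\bT^+,\qquad\nu\circ r=\nu .
\]
Choose a finite Galois extension $K/k_0$ containing $L$ such that $G_K$ fixes the Hodge classes of $B$. Put $\Pi=\Gal(K/k_0)$. Then $\bG_B(\sigma)$ and $\gamma(\sigma)$ depend only on the image of $\sigma$ in $\Pi$.

\smallskip\noindent
\emph{Step 1: equivariance of $r$.} We claim that for geometric points $x\in\bG_B(\sigma)$, $y\in\bN^+_{\gamma(\sigma)}$, and $m\in\bM$,
\begin{equation}\label{E:equivariance}
r(xmx^{-1})=y\,r(m)\,y^{-1}.
\end{equation}
Write $\gamma=\gamma(\sigma)$, and let $\chi_\lambda$ be the character by which $\bM$ acts on $W_\lambda\otimes_E\C$. By the definition of $\bG_B(\sigma)$, we have $x\alpha x^{-1}=\sigma(\alpha)$ for $\alpha\in\End(B_\Qbar)_\Q$. So $x$ carries $H_1(A_\lambda,\Q)\otimes_E\C$ to $H_1(\sigma A_\lambda,\Q)\otimes_E\C$. On the second space $\bM$ acts by $\chi_{\gamma\lambda}$. Therefore $\chi_{\gamma\lambda}(xmx^{-1})=\chi_\lambda(m)$.

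The element $y$ carries $W_\lambda\otimes_E\C$ to $W_{\gamma\lambda}\otimes_E\C$. Hence the two sides of \eqref{E:equivariance} act in the same way on $W\otimes_E\C$. They also have the same similitude factor, so they are equal.

\smallskip\noindent
\emph{Step 2: an extension of $\Pi$ by $\bT$.} For $\sigma\in\Pi$, let $P_\sigma$ be the $F$-variety of morphisms $f\colon\bG_B(\sigma)_F\to\bN^+_{\gamma(\sigma)}$ that satisfy
\[
f(xm)=f(x)\,r(m),\qquad\nu\circ f=\nu.
\]
Such a morphism is determined by its value at one point, and this value is arbitrary apart from its similitude factor. So $P_\sigma$ is a torsor under $\bT$, acting by left multiplication. By \eqref{E:equivariance} we also have $f(mx)=r(m)f(x)$. The rule
\[
(ff')(xx')=f(x)f'(x')
\]
is therefore well defined. It makes $P=\coprod_\sigma P_\sigma$ an algebraic group over $F$, with identity element $r$, which is an extension of $\Pi$ by $\bT$.

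\smallskip\noindent
\emph{Step 3: each $P_\sigma$ has a point at every real place.} Fix a real place $s$ and extend scalars along it. Complex conjugation on $\bN(\C)$ is then $\bar y=b^{-1}(y^*)^{-1}b$. Choose $\varphi\in\Phi$ in the component $\gamma(\sigma)$; it remains a unitary matrix under $s$. Put
\[
y=|b|^{-1/2}\varphi\,|b|^{1/2}.
\]
The matrix $|b|^{1/2}$ lies in $\Gm\cdot T_\C$, so $y$ lies in the same component of $\bN(\C)$ as $\varphi$. We have $(y^*)^{-1}=|b|\,y\,|b|^{-1}$. With \eqref{E:sign} this gives
\[
\bar y=\varepsilon y\varepsilon=r(h(i))^{-1}\,y\,r(h(i)).
\]
Choose $x\in\bG_B(\sigma)(\C)$ as in \eqref{E:unitary}, and let $f\in P_\sigma(\C)$ be the point with $f(x)=y$. Then
\[
f(\bar x)=f\bigl(h(i)^{-1}xh(i)\bigr)=r(h(i))^{-1}\,y\,r(h(i))=\overline{f(x)}.
\]
Thus $f$ is a real point of $P_\sigma$.

\smallskip\noindent
\emph{Step 4: a finite supplement.} Torsors under the norm-one torus of $E/F$ are classified by $F^\times$ modulo norms from $E$. One that has points at all real places is represented by a totally positive element $a$, and it becomes trivial over the totally real field $F(\sqrt a)$. By Step~3, the map $P(\Qtr)\to\Pi$ is therefore surjective.

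Its kernel is a power of $\{z\in\Qcm:z\bar z=1\}$. This group is divisible, because every conjugate of every root of such a $z$ has absolute value $1$. By Lemma~\ref{L:supplement}, there is a finite subgroup $\Psi\subset P(\Qtr)$ that surjects onto $\Pi$. We enlarge $F$ so that $\Psi\subset P(F)$, leaving $B$ unchanged.

\smallskip\noindent
\emph{Step 5: the variety $A_1$.} Take $k$ and $\eta\colon G_k\to\Psi$ from Lemma~\ref{L:lift}. Then $\gamma(G_k)=\Gamma$. Let $B'=B_k\otimes\Z[\Psi]$ be the Weil restriction to $k$ of the base change of $B$ to the field cut out by $\eta$. Its homology is $H_1(B,\Q)\otimes\Q[\Psi]$, and $\bG_{B'}(\sigma)=\bG_B(\sigma)\times\{\eta(\sigma)\}$. Thus $\bG_{B'}$ has identity component $\bM$ and component group $\Psi$.

The map $(x,f)\mapsto f(x)$ is a homomorphism $\bG_{B',F}\to\bN^+$ that extends $r$ and respects $\nu$. By adjunction it makes $W$ a $\Q$-representation of $\bG_{B'}$, extending the action of $\bM$. This representation embeds in the one induced from its restriction to $\bM$, and hence in a power of $H_1(B',\Q)$. So it is the homology of an abelian subvariety $A_1$ of a power of $B'$, defined over $k$.

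The inclusion for $\bG_{A_1}(\sigma)$ holds by construction. Finally, $\bG_{B'}$ multiplies $\psi$ by $\nu$. Hence $G_k$ multiplies it by the cyclotomic character, and $\psi$ is defined over $k$.
\end{proof}

\subsection{Realization of \texorpdfstring{$G$}{G}}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
Necessity is Proposition~\ref{P:upper}. For sufficiency, take $A_1$ from Proposition~\ref{P:descent}. Let $\bH$ be the smallest normal $\Q$-subgroup of $\Res_{F/\Q}\bU^0$ that contains $\Hg(A_1)$. It is connected and reductive. Its connected normal subgroups are normal in $\Res_{F/\Q}\bU^0$, so it satisfies hypothesis (i) of Proposition~\ref{P:deform}. It satisfies (ii) because $\bG_{A_1}$ normalizes both $\Res_{F/\Q}\bU^0$ and $\Hg(A_1)$. We obtain an abelian variety $A$ that satisfies the Mumford--Tate conjecture and has
\[
\bG^1_A=\bH\cdot\bG^1_{A_1}\subseteq\Res_{F/\Q}\bU .
\]
The field $E$ commutes with $\bG_A$, so $E\subseteq\End(A)_\Q$.

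The group $\bG_A^1(\C)$ acts on $W\otimes_E\C=\C^n$ through a subgroup of $G_\C$. The group $\bH$ contains every Galois conjugate $\sigma h$ of the cocharacter $h$, and $\sigma h$ acts on $\C^n$ as $\mu(\sigma^{-1})$. The image of $\bH_\C$ is thus a normal subgroup of $G^0_\C$ that contains every $\theta\in\Sigma$. Every Hodge circle is conjugate to an element of $\Sigma$, so by the Hodge condition this image is $G_\C^0$. The image of $\bG^1_{A_1}(\C)$ meets every component of $G_\C$, since $\gamma(G_k)=\Gamma$. Hence the image of $\bG_A^1(\C)$ is $G_\C$, and $\ST(A,E)=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
Only sufficiency remains. Write the symplectic representation $\C^{2g}$ of $G$ as
\[
\bigoplus_pU_p\ \oplus\ \bigoplus_q(U_q\oplus U_q^\vee),
\]
where all the summands are irreducible and each $U_p$ is symplectic. The group $G$ acts faithfully on $\bigoplus_pU_p\oplus\bigoplus_qU_q$ and satisfies the Hodge condition there. Apply the construction above to this representation. We obtain $A$ and a $\bG_A$-stable decomposition $W=\bigoplus_pW_p\oplus\bigoplus_qW_q$ into $E$-subspaces that are orthogonal for $[\,,\,]$.

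Each $W_p$ has a nondegenerate $E$-bilinear alternating form $\beta$ invariant under $\bU$. Define a conjugate-linear map $J$ on $W_p$ by $\beta(v,w)=[v,Jw]$. It commutes with $\bU$. By Schur's lemma $J^2$ is a scalar $a$, and $a\in F^\times$ because it commutes with $J$. We have
\[
[Jv,Jv]=\beta(Jv,v)=-\beta(v,Jv)=-a\,[v,v].
\]
At a real place, $J$ commutes with the element $i\varepsilon$ of \eqref{E:sign}. Being conjugate-linear, it interchanges the two eigenspaces of $\varepsilon$. The form $[\,,\,]$ is definite on these eigenspaces, with opposite signs. Hence $a$ is totally positive.

We may assume that $F$ was enlarged to contain $\sqrt a$ before $A$ was constructed, and rescale $\beta$ so that $J^2=1$. Then
\[
W'=\bigoplus_pW_p^{J=1}\ \oplus\ \bigoplus_qW_q
\]
is a $\bG_A$-stable $F$-subspace of $W$. It is the homology of an abelian subvariety $A'$, on which $F$ acts by endomorphisms that are self-adjoint for $\psi$. The representation $W'\otimes_F\C$ of $G_\C$ is the original representation $\C^{2g}$. Therefore $\ST(A',F)=G$. The Mumford--Tate conjecture passes from $A$ to $A'$.
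\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ladic}]
The Zariski closure of the Galois image on $V_\ell(A)\otimes\Qbar_\ell$ is reductive \cite{Fal83} and contains the scalars \cite{Bog80}. Its identity component is generated by cocharacters with weights in $\{0,1\}$ \cite[Theorem~3.18]{Pin98}. These properties pass to its image on a subrepresentation, so (i) implies (ii).

Conversely, assume (ii) and fix an isomorphism $\Qbar_\ell\simeq\C$. Let $G$ be a maximal compact subgroup of $\bL(\C)$. The scalar circle is a Hodge circle of $G$. For a cocharacter $\xi$ with weights in $\{0,1\}$, the map $u\mapsto u^{-1}\xi(u)^2$ is conjugate to a Hodge circle of $G$. So $G$ satisfies the Hodge condition. For the variety given by Theorem~\ref{T:main}(a), the Galois image on $H_1(A,\Q)\otimes_E\Qbar_\ell$ is Zariski dense in $\Gm\cdot G_\C=\bL$.
\end{proof}

\section{The lower bound with rational coefficients}

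\subsection{Connected groups}

\begin{proof}[Proof of Theorem~\ref{T:connected}]
Necessity is Proposition~\ref{P:upper}. Let $\theta$ and $\rho$ be given.

We first construct a rational model. The group $\Out(G,V)$ acts by pinned automorphisms on the split $\Q$-form of $G_\C$. It acts compatibly on the rational model $\bigoplus_\lambda L(\lambda)^{m_\lambda}$ of $V$, by permuting the summands and their chosen highest weight vectors. Twisting by $\rho$ gives a $\Q$-form $(\bH_0,W_0)$ of the pair $(G_\C,V)$, for which $G_\Q$ acts on the based root datum through $\rho$.

Let $\bJ\subseteq\GL(W_0)$ be the product of $\bH_0$ and its centralizer. This group is connected and reductive. It consists of the elements that normalize $\bH_0$ and induce inner automorphisms of it.

We next specify the real form that we want. Let $J$ be the conjugate-linear isometry of $V$ that commutes with $\USp(2g)$, with $J^2=-1$, so that $\omega(v,w)=\langle v,Jw\rangle$ is the symplectic form. The map $\kappa=\theta(i)J$ is a conjugate-linear involution that normalizes $G_\C$ and commutes with $\theta$. Thus $\theta$ defines a complex structure on the real vector space $V^\kappa$. On that space $\omega(v,w)=\langle\theta(i)v,w\rangle$ is real, and $\omega(v,\theta(i)v)>0$ for $v\neq0$.

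The real form of $G_\C$ defined by $\kappa$ is inner to the compact form. So $\kappa$ acts on the based root datum by $\iota$, which equals $\rho(c)$. Hence $\kappa$ differs from the real structure of $W_0$ by a cocycle with values in $\bJ(\C)$. For a connected group the map $H^1(\Q,\bJ)\to H^1(\R,\bJ)$ is surjective \cite[Proposition~6.17]{PR94}. Twisting by a preimage of this class gives a $\Q$-form $(\bH,W)$ with the same action $\rho$, whose real form is the one defined by $\kappa$.

We can therefore regard $\theta$ as a complex structure $h\colon\U(1)\to\bH(\R)$ on $W$. The rational $\bH$-invariant alternating forms on $W$ are dense among the real ones. Any such form $\psi$ that is close enough to $\omega$ polarizes $h$. By condition (ii), $h$ does not factor through a proper normal $\Q$-subgroup of $\bH$.

These properties are preserved when $h$ is conjugated by $\bH(\R)$. Every maximal torus of $\bH_\R$ is $\bH(\R)$-conjugate to one defined over $\Q$, so we may assume that $h$ factors through a $\Q$-torus. Then $(W,h)$ is the homology of an abelian variety $A_1$ of CM type. Take a model over a number field large enough that $\psi$ is defined over it and $\bG_{A_1}$ is connected. Proposition~\ref{P:deform} gives a $g$-dimensional abelian variety $A$ with $\bG_A^1=\bH$, so $\ST(A)=G$.
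\end{proof}

\subsection{The inverse Galois problem}

The following observation is due to Serre; see \cite{KM01}.

\begin{lemma}\label{L:real}
Every finite group $\Gamma$ is a quotient of a finite group $\tilde\Gamma$, with abelian kernel, such that every involution of $\tilde\Gamma$ maps to $1$. If $\tilde\Gamma$ is a Galois group over $\Q$, then $\Gamma$ is the Galois group of a totally real extension of $\Q$.
\end{lemma}

\begin{proof}
Write $\Gamma=\mathcal F/R$ with $\mathcal F$ free of finite rank, and put $\tilde\Gamma=\mathcal F/[R,R]R^2$. Suppose that the image of $x\in\tilde\Gamma$ generates a subgroup of $\Gamma$ of order $2$. The inverse image of this subgroup in $\mathcal F$ is free, so its map to $\Z/2\Z$ lifts to $\Z/4\Z$. The lift kills $[R,R]R^2$ and takes $x$ to a generator. Hence $x^2\neq1$. The last assertion follows by considering complex conjugation.
\end{proof}

\begin{lemma}\label{L:rigid}
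Let $\Gamma$ be a finite group of order at least $6$. Let $\pi$ be a permutation of $\Gamma$ that takes each subset of size at most $3$ to a left translate of that subset. Then $\pi$ is a left translation.
\end{lemma}

\begin{proof}
We may assume that $\pi(1)=1$. Considering $\{1,a\}$ shows that $\pi(a)\in\{a,a^{-1}\}$ for every $a$. Suppose that $\pi(a)=a^{-1}\neq a$, and let $b\notin\{1,a,a^{-1},a^2\}$. The translates of $\{1,a,b\}$ that contain $1$ are
\[
\{1,a,b\},\qquad\{1,a^{-1},a^{-1}b\},\qquad\{1,b^{-1},b^{-1}a\}.
\]
Only the second contains $a^{-1}$. Hence $a^{-1}b=\pi(b)\in\{b,b^{-1}\}$, which forces $b^2=a$.

Now choose $b\notin\{1,a^{\pm1},a^{\pm2}\}$. The conclusion applies to both $b$ and $ab$. So $b$ commutes with $a$, and $a=(ab)^2=a^3$. This contradicts $a\neq a^{-1}$.
\end{proof}

\begin{definition}
Let $\Gamma$ be a group of order $n\geq7$. For $S\subseteq\Gamma$, let $\epsilon_S\in\Z^\Gamma$ have coordinates $-1$ on $S$ and $+1$ elsewhere. We view it as a character of $\U(1)^\Gamma$. There are at most $n^2$ orbits of subsets of size at most $3$ under left translation. Number them $1,2,\dots$, and let $m(S)$ be the number of the orbit of $S$. The torus $T_\Gamma\subseteq\USp(2g)$ is the image of $\U(1)^\Gamma$ acting on
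\[
V=\bigoplus_{\#S\leq3}\bigl(\C(\epsilon_S)\oplus\C(-\epsilon_S)\bigr)^{m(S)}.
\]
Here $g=\sum_Sm(S)\leq n^5$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{T:IGP}]
(a) The characters $\pm\epsilon_S$ with $\#S\leq3$ are distinct, since $n\geq7$. The characters $\epsilon_{\{x\}}$ form a basis of $\Q^\Gamma$, so $T_\Gamma$ has dimension $n$. The $n$ coordinate circles are Hodge circles that generate $T_\Gamma$, and $\Gamma$ permutes them transitively. Hence the strong Hodge condition holds.

We show that $\Out(T_\Gamma,V)=\Gamma\times\{\pm1\}$. An element $\alpha$ of this group permutes the weights of each multiplicity. After multiplying by $-1$ if necessary, it fixes $\epsilon_\emptyset$, and it permutes the $\epsilon_{\{x\}}$ up to sign. The relation
\[
\sum_{x\in\Gamma}\epsilon_{\{x\}}=(n-2)\,\epsilon_\emptyset
\]
shows that all these signs are positive. So $\alpha$ is induced by a permutation $\pi$ of $\Gamma$, and $m(\pi S)=m(S)$ whenever $\#S\leq3$. By Lemma~\ref{L:rigid}, $\pi$ is a left translation.

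Here $\iota=-1$. A subgroup containing $\iota$ has the form $\Gamma'\times\{\pm1\}$, and each of its orbits of circles generates a torus of dimension at most $\#\Gamma'$. By Theorem~\ref{T:connected}, the torus $T_\Gamma$ is therefore a Sato--Tate group exactly when there is a surjection $G_\Q\to\Gamma\times\{\pm1\}$ taking $c$ to $(1,-1)$. Such a surjection gives a totally real $\Gamma$-extension of $\Q$. Conversely, adjoining $i$ to a totally real $\Gamma$-extension gives such a surjection.

(b) Suppose that every finite group is a Galois group over $\Q$, and let $G$ satisfy the strong Hodge condition. By Lemma~\ref{L:real} there is a surjection $\rho_0\colon G_\Q\to\Out(G,V)$ with $\rho_0(c)=1$. Put $\rho(\sigma)=\rho_0(\sigma)$ if $\sigma$ fixes $i$, and $\rho(\sigma)=\iota\rho_0(\sigma)$ otherwise. This is a homomorphism because $\iota$ is central. It takes $c$ to $\iota$, and it is surjective because $\rho_0$ is surjective on $G_{\Q(i)}$. By Theorem~\ref{T:connected}, $G$ is a Sato--Tate group. The converse follows from (a), since every finite group is a quotient of one of order at least $7$.

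(c) If $\Gamma=\Out(G,V)$ is solvable, then so is the group $\tilde\Gamma$ of Lemma~\ref{L:real}. By Shafarevich's theorem \cite[Theorem~9.6.1]{NSW08}, $\tilde\Gamma$ is a Galois group over $\Q$, and the argument for (b) applies. Finally, $\Out(G,V)$ acts faithfully on the weights of $V$, which form at most $g$ pairs $\{\pm\lambda\}$. It therefore embeds in $\mathrm C_2\wr\mathrm S_g$, which is solvable for $g\leq4$.
\end{proof}

\end{document}
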